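\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Multiplicities of eigenvalues]{Multiplicities of eigenvalues of surfaces and the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first nonzero Laplacian eigenvalue of a closed orientable surface of genus $g$ has multiplicity $O(g/(\log g)^3)$ for every Riemannian metric. In particular, for hyperbolic surfaces no hypothesis on short geodesics is needed. The analogous bound holds for connected graphs of bounded degree with arbitrary edge weights. The method also proves the conjecture that, on a transient vertex-transitive graph with spectral radius $\rho$, the return probability of simple random walk is $O(\rho^n n^{-3/2})$.
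\end{abstract}

\maketitle

\section{Introduction}

Let $X_g$ be a closed, connected, orientable Riemannian surface of genus $g\ge2$. We list the eigenvalues of its Laplacian with repetition as
\[
0=\lambda_0<\lambda_1\le\lambda_2\le\cdots,
\]
and write $m(\lambda)$ for the multiplicity of $\lambda$. Nodal arguments bound $m(\lambda_1)$ linearly in $g$. The published sublinear bounds all require control of the curvature, together with a further geometric or spectral hypothesis. Our first result requires neither.

\begin{theorem}\label{thm:1}
There is a universal constant $K$ such that, for every Riemannian metric on $X_g$ and every $1\le k\le g/2$,
\[
m(\lambda_k)\le K\,\frac{g}{\big(\log(g/k)\big)^3}.
\]
In particular, $m(\lambda_1)\le Kg/(\log g)^3$.
\end{theorem}

\begin{remark*}
\begin{enumerate}
\item For a hyperbolic surface with $N_\epsilon$ simple closed geodesics shorter than $2\epsilon$, He--Wu--Zhang \cite{HWZ} proved
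\[
m(\lambda_1)\ll \epsilon^{-2}g\big/\log\log\frac{10g}{N_\epsilon+1}.
\]
They point out that sublinearity was unknown when a whole pants decomposition is pinched. Theorem \ref{thm:1} settles that case.
\item Fortier Bourque--Petri \cite{FP} obtained the order $g/(\log g)^3$ for hyperbolic surfaces whose $\lambda_1$ lies in a certain window of width about $(\log g)^{-2}$ just above $1/4$. The exponent $3$ is natural there: the Plancherel measure of the hyperbolic plane gives mass $\asymp t^{3/2}$ to $[\frac14,\frac14+t]$, and the trace formula resolves $t\asymp(\log g)^{-2}$. Theorem \ref{thm:1} gives the same saving wherever $\lambda_1$ lies and whatever the metric is.
\end{enumerate}
\end{remark*}

The proof builds test functions from maxima of eigenfunctions. Such a maximum is a subsolution of the eigenvalue equation. Cutting it off over $R\asymp\log(g/k)$ logarithmic levels costs only $R^{-2}$ times its mass, and produces a test function of small support. The main new step is to apply this to a sum of two subsolutions. One is the modulus of an eigenfunction, and the other is a maximum of eigenfunctions that peak where the first one is large. The cross term bounds the squared weak $L^2$ norm of the first function with a gain of $R^4$. Passing from weak $L^2$ to $L^2$ loses the number of levels, which is $O(R)$. This leaves $R^3$.

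Our second result is the discrete counterpart.

\begin{theorem}\label{thm:2}
Let $G$ be a connected graph with $n$ vertices and maximum degree at most $d$. Let $H$ be a real symmetric matrix indexed by its vertices, whose off-diagonal entries are negative on edges and zero elsewhere. Let $\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $H$. Then for $1\le k\le n/2$,
\[
m(\lambda_k)\le K_d\,\frac{n}{\big(\log(n/k)\big)^3},
\]
where $K_d$ depends only on $d$.
\end{theorem}

This applies to the second largest eigenvalue of the adjacency matrix, and to Laplacians with arbitrary conductances.

On infinite graphs the same idea gives a sharp result. Let $p_n$ be the probability that simple random walk is at its starting point at time $n$, and let $\rho=\limsup p_n^{1/n}$ be the spectral radius.

\begin{theorem}\label{thm:3}
On every connected, locally finite, transient, vertex-transitive graph there is a constant $K$ such that
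\[
p_n\le K\rho^n n^{-3/2}\qquad\text{for all } n\ge1 .
\]
\end{theorem}

\begin{remark*}
This statement is recorded as a folklore conjecture by Tang \cite{Tang}, who proved it for graphs with a closed, transitive, amenable and nonunimodular group of automorphisms. For hyperbolic groups it follows from Gou\"ezel's local limit theorem \cite{Gou}, and the case $\rho=1$ is classical. We know of no earlier proof in general. Regular trees show that the exponent $3/2$ cannot be improved.
\end{remark*}

\subsection*{Related works}
Cheng \cite{Cheng} gave the first bound on $m(\lambda_k)$ in terms of $g$ and $k$. Besson \cite{Besson} proved
\begin{equation}\label{eq:besson}
m(\lambda_k)\le 4g+2k+1,
\end{equation}
and Nadirashvili \cite{Nad} refined this. For arbitrary metrics, the best published bound on $m(\lambda_1)$ in large genus is S\'evennec's $2g+3$ \cite{Sev}. Letrouit--Machado \cite{LM} proved $m(\lambda_1)\ll g/\log\log g$ under pinched negative curvature and a lower bound on the injectivity radius, and \cite{HWZ} allowed short geodesics in the hyperbolic case.

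Both papers adapt the theorem of Jiang--Tidor--Yao--Zhang--Zhao \cite{JTYZZ} that the second adjacency eigenvalue of a connected graph of bounded degree has multiplicity $O(n/\log\log n)$. Small powers of $\log n$ were saved for the normalized adjacency matrix by McKenzie--Rasmussen--Srivastava \cite{MRS}. Fraczyk--Hayes--Sudan--Zhao \cite{FHSZ} improved the bound for expanders and studied the spectral measure near its edge for unimodular random graphs. Haiman--Schildkraut--Zhang--Zhao \cite{HSZZ} showed that $n/\log\log n$ is sharp for the number of eigenvalues in a window of width $O(1/\log n)$. Our proofs of Theorems \ref{thm:1} and \ref{thm:2} avoid this obstruction by using arbitrary, possibly very ill-conditioned, changes of basis in the exact eigenspace.

Several of our tools are classical. The change of basis is a variant of the isotropic positions of Lewis \cite{Lewis} and Forster \cite{Forster}. Localized test functions were built from spectral embeddings by Lee--Oveis Gharan--Trevisan \cite{LOT}. Cutoff arguments of the type used here are familiar from the theory of stable solutions, as in \cite{FCS}. The operator $A$ of Section \ref{sec:2} is a Birman--Schwinger operator.

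\subsubsection*{Colin de Verdi\`ere's conjecture}
Colin de Verdi\`ere \cite{CdV} proposed a formula of order $\sqrt g$ for the largest possible value of $m(\lambda_1)$, and hyperbolic surfaces attaining this order were constructed in \cite{CCdV}. The formula itself fails in genus $10$, $17$ and $37$ \cite{FGPP}. We do not determine the true growth rate, and we do not claim that Theorem \ref{thm:1} or Theorem \ref{thm:2} is sharp.

\subsection*{Notations}
The letters $C$ and $c$ denote positive constants that may change from line to line. They are universal in Sections \ref{sec:2}--\ref{sec:4}, depend on $d$ in Section \ref{sec:5}, and depend on the graph in Section \ref{sec:6}. We write $f\ll h$ for $f\le Ch$, and $f\asymp h$ if also $h\ll f$. The Laplacian $\Delta$ is nonnegative, $\D$ is the unit disc, and $t_+=\max(t,0)$.

\subsection*{Plan of the paper}
Section \ref{section2} decomposes the surface in a way adapted to the eigenvalue. Section \ref{sec:3} normalizes the eigenspace and concentrates its energy on $O(g)$ pairs of points. Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3} are proved in Sections \ref{sec:4}, \ref{sec:5} and \ref{sec:6}. The last of these is independent of the others and shows the main idea in its simplest form.

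\section{Thick-thin decomposition}\label{sec:2}\label{section2}

In Sections \ref{sec:2}--\ref{sec:4} we fix $X=X_g$ and $1\le k\le g/2$. Let $E$ be the eigenspace of $\lambda_k$, and let $m=\dim E$. In any metric conformal to the given one, the quadratic form of the original operator $\Delta-\lambda_k$ reads
\[
Q(f)=\int_X |\nabla f|^2-Vf^2
\]
with $V>0$ smooth. In that metric we put $L=\Delta-V$, so that $E=\ker L$.

Call an open set $\Omega$ \emph{stable} if $Q\ge0$ on $H^1_0(\Omega)$, and \emph{unstable} otherwise. At most $k$ eigenvalues are smaller than $\lambda_k$. Hence, by the min-max principle,
\begin{equation}\label{eq:courant}
\text{there are no $k+1$ pairwise disjoint unstable open sets.}
\end{equation}

Consider a hyperbolic Riemann surface of finite type and Euler characteristic $\chi$. In each standard cusp, and in the standard collar of each geodesic shorter than a small fixed constant (see \cite[Chapter 4]{Buser}), rescale the hyperbolic metric conformally so that the part bounded by the circles of length $1$ becomes a flat cylinder of circumference $1$. Smooth the transition. We call the result the \emph{flattened metric}. It has \emph{bounded geometry}, meaning curvature in $[-C,C]$ and injectivity radius at least $c$. There are $O(|\chi|)$ cylinders, and their complement has area $O(|\chi|)$.

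\begin{lemma}\label{lem:discs}
There are a universal $\epsilon_1>0$ and a set $P\subset X$ of at most $2k$ points with the following property. If $\iota:\D\to X$ is a conformal embedding whose image contains at most one point of $P$, then $\iota(\epsilon_1\D)$ is stable.
\end{lemma}

\begin{proof}
We use the flattened metric of $X$. First, every conformal embedding satisfies $|\iota'(0)|\le C$. Outside the cylinders this is the Schwarz--Pick lemma. If $\iota(0)$ lies in a cylinder, the same lemma shows that $\iota$ maps a disc of fixed radius into the standard collar. That collar is conformally a flat cylinder of circumference $1$. By Koebe's one-quarter theorem it contains an embedded flat disc of radius $c|\iota'(0)|$, which gives the bound.

Applying this bound at all points of $\frac12\D$, we see that $\iota$ maps a disc of fixed radius into an isothermal chart in which the metric is uniformly comparable to the Euclidean one. By Koebe's distortion theorem there is a universal $\epsilon_1$ such that, for $x=\iota(0)$ and some $r>0$,
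\[
\iota(\epsilon_1\D)\subset B(x,r)\subset B(x,5r)\subset\iota(\D).
\]

Now choose unstable balls $B_1,B_2,\dots$ as follows. Among the unstable balls disjoint from those already chosen, take one whose radius is at most twice the infimum of their radii. This infimum is positive because $V$ is bounded. By \eqref{eq:courant} the process stops after at most $k$ steps. Let $P$ contain two points of each $B_j$.

If $\iota(\epsilon_1\D)$ is unstable, then so is $B(x,r)$. The first $B_j$ that meets $B(x,r)$ has radius at most $2r$. So $B_j\subset B(x,5r)\subset\iota(\D)$, and the image contains two points of $P$.
\end{proof}

\begin{lemma}\label{lem:decomp}
There are a conformal metric of bounded geometry on $X$ and a compact subsurface $Y\subset X$ such that the following hold.
\begin{enumerate}
\item $\area(Y)\le Cg$.
\item Each component $Z$ of $X\setminus Y$ is a disc or an annulus. The boundary circles of these components, called \emph{ends}, have length $\asymp1$. Their open $3$-neighborhoods are pairwise disjoint flat cylinders.
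\item There is a universal $C_0$ such that $Q(\psi)\ge-C_0\int_Y\psi^2$ for all $\psi\in H^1(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the flattened metric of $X\setminus P$ and multiply it by a large universal constant. By Lemma \ref{lem:discs} we may then assume that every ball of radius $1$ is stable.

Each cusp, together with its puncture, is a conformal disc containing one point of $P$. After an initial segment of bounded length is removed, it is therefore a stable disc. We change the conformal factor beyond depth $20$ in this disc so as to cap it off with bounded geometry.

Next move along each finite cylinder in steps of length $1$. As soon as the segment traversed since the last cut is unstable, cut out the last step and start again. By \eqref{eq:courant} there are at most $k$ cuts in total, and the cylinders that remain are stable.

Call the stable discs, and the remaining cylinders of length at least $20$, \emph{tubes}. In each tube let $Z$ be the set of points at distance more than $3$ from the boundary, and let $Y$ be the complement of all the sets $Z$. Since $k\le g$, (1) and (2) hold.

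Choose Lipschitz functions $\chi_j$ with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le C_0\mathbf 1_Y$, each supported in a tube or in a unit ball centered in $Y$. Then $Q(\chi_j\psi)\ge0$ for each $j$, and (3) follows from the identity
\[
Q(\psi)=\sum_jQ(\chi_j\psi)-\int_X\psi^2\sum_j|\nabla\chi_j|^2. \qedhere
\]
\end{proof}

From now on we use this metric. Put $W=2C_0\mathbf 1_Y$. Then
\begin{equation}\label{eq:coercive}
Q(\psi)+\int W\psi^2\ge\frac12\int W\psi^2 .
\end{equation}
The ground state of $L+W$ vanishes nowhere, so the lowest eigenvalue of $L+W$ is positive and its Green's function is positive. Define
\[
AF=(L+W)^{-1}(WF).
\]
Thus $AF(x)=\int F\,d\alpha_x$, where $\alpha_x$ is a positive measure with support $Y$. Also $Af=f$ for $f\in E$.

Let $\sS$ be the set of nonnegative Lipschitz functions $F$ with $LF\le0$ weakly. A nonnegative function of the form $N(\Phi)$ belongs to $\sS$ whenever $\Phi$ is a vector of elements of $E$ and $N$ is a supremum of a bounded family of linear forms.

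\begin{lemma}\label{lem:harnack}
Let $F,F_0\in\sS$, and suppose that $u=AF_0$ is not zero. Put $s=AF/u$.
\begin{enumerate}
\item $AF\ge F$, and $-L(AF)=W(AF-F)\ge0$.
\item If $\dist(x,x')\le r$, then $s(x)\le C_rs(x')$ and $\int_{B(x,1)}u^2\le C_r\int_{B(x',1/2)}u^2$, where $C_r$ depends only on $r$.
\item On $X\setminus Y$ we have $\dv(u^2\nabla s)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $(L+W)(AF-F)=-LF\ge0$. We may assume $AF>0$. By (1), $-L(AF)=\beta AF$ and $-Lu=\beta_0u$ with $0\le\beta,\beta_0\le W$. Consequently
\begin{equation}\label{eq:ratio}
-\dv(u^2\nabla s)=(\beta_0-\beta)u^2s ,
\end{equation}
which gives (3).

Since $V>0$, we have $(\Delta+2C_0)u\ge0$. In dimension two the weak Harnack inequality for supersolutions holds with every finite exponent \cite[Theorem 8.18]{GT}. So on every ball $B$ of radius at most $c$, the mean of $u^2$ is at most $C\inf_Bu^2$. Thus $u^2$ is locally a Muckenhoupt $A_1$ weight, hence an $A_2$ weight, with a universal constant. In particular it is doubling.

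For an $A_2$ weight $\omega$, positive solutions of $-\dv(\omega\nabla s)=b\,\omega s$ satisfy the local Harnack inequality, with a constant depending only on the $A_2$ constant, the ellipticity of the metric and $\|b\|_\infty$ (see \cite{FKS,Gut}). Apply this to \eqref{eq:ratio}. Chaining balls gives (2).
\end{proof}

\section{Mass distribution of eigenfunctions}\label{sec:3}

Put
\[
\delta=(k/g)^{1/16},\qquad R=\log(1/\delta).
\]
If $\delta$ is bounded below, Theorem \ref{thm:1} follows from \eqref{eq:besson}. It also holds if $m<\delta g$. So we assume that $\delta$ is smaller than a suitable universal constant and that
\begin{equation}\label{eq:mlarge}
m\ge\delta g.
\end{equation}

Cover $X$ with bounded overlap by $O(g)$ \emph{cells}, namely unit balls centered in $Y$ and the $1$-neighborhoods of the components $Z$. By Lemma \ref{lem:harnack} and the maximum principle, every ratio $s$ as in that lemma satisfies
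\begin{equation}\label{eq:cell}
\sup_Us^2\le C\int_{U\cap Y}s^2\qquad\text{for every cell } U.
\end{equation}

Call an open set \emph{small} if it meets at most $\delta^{-8}$ cells. Take a maximal family of pairwise disjoint small unstable sets. It has at most $k$ members. Let $X_0$ be the union of the cells that meet them, and put $Y_0=X_0\cap Y$. Then $\area(Y_0)\ll k\delta^{-8}=\delta^8g$, and
\begin{equation}\label{eq:small}
\text{every small open set disjoint from $X_0$ is stable.}
\end{equation}

To a nonzero map $\Phi:X\to\R^m$ with components in $E$ we associate
\[
u=A|\Phi|,\qquad \Theta=\frac\Phi u,\qquad \theta=\frac{\Phi}{|\Phi|},\qquad d\mu=-u\,Lu\,dx=W(1-|\Theta|)u^2\,dx .
\]
Here $\theta$ is defined where $\Phi\ne0$. As $A\Phi=\Phi$, the map $\Phi$ does not vanish identically on $Y$, so $u>0$. Also $|\Theta|\le1$. The measure $\mu$ is nonzero, since $Lu=0$ would give $\int Vu=0$.

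Each $\Pi_x=|\Phi|\alpha_x/u(x)$ is a probability measure, and for every seminorm $N$ on $\R^m$,
\begin{equation}\label{eq:average}
\frac{AN(\Phi)}{u}(x)=\int N(\theta)\,d\Pi_x .
\end{equation}

\begin{lemma}\label{lem:position}
One can choose $\Phi$ such that $\mu(X)=1$ and, for each of the three measures $\omega=\mu,\ dx|_Y,\ dx|_{Y_0}$,
\[
\iint\ip{\theta}{\xi}^2\,d\Pi_x\,d\omega(x)\le\frac3m\,\omega(X)\,|\xi|^2\qquad\text{for all }\xi\in\R^m .
\]
\end{lemma}

\begin{proof}
Let the components of $\Phi_0$ be a basis of $E$. Let $T$ range over the compact convex set of positive semidefinite matrices of trace $1$. Put $\Phi_T=T^{1/2}\Phi_0$, and let $u_T$ and $\mu_T$ be the associated objects. Let $\omega_T$ be the sum of $\mu_T$, $dx|_Y$ and $dx|_{Y_0}$, each normalized to have mass $1$. We omit the last term if $Y_0$ is empty. For $\epsilon>0$ the matrix
\[
\Sigma_\epsilon(T)=\int\frac1{u_T}\,A\Big(\frac{\Phi_0\Phi_0^{\mathsf T}}{|\Phi_T|+\epsilon}\Big)\,d\omega_T
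\]
is continuous in $T$. It is positive definite, because no nonzero element of $E$ vanishes on $Y$.

By Brouwer's theorem there is a $T$ proportional to $\Sigma_\epsilon(T)^{-1}$. Then $T^{1/2}\Sigma_\epsilon(T)T^{1/2}=tI$ for some $t>0$. Taking traces gives
\[
tm\le\int u_T^{-1}A|\Phi_T|\,d\omega_T\le3 .
\]
Therefore
\[
\int\frac1{u_T}\,A\Big(\frac{\ip{\Phi_T}{\xi}^2}{|\Phi_T|+\epsilon}\Big)\,d\omega_T\le\frac3m|\xi|^2 .
\]
Let $\epsilon\to0$ along a sequence for which $T$ converges. The limit may be singular, but it has trace $1$, so the limiting map $\Phi$ is nonzero. The inequality passes to the limit. Multiplying $\Phi$ by a constant gives $\mu(X)=1$.
\end{proof}

Fix this $\Phi$. For $z$ within distance $2$ of $Y$, put
\[
M(z)=\int_{B(z,1)}u^2,\qquad Y_z=Y\cap B(z,3).
\]
The set $Y_z$ contains a ball of radius $1/2$, so $\int_{Y_z}u^2\asymp M(z)$.

The next lemma is where the genus enters. It says that $O(g)$ pairs of points account for a fixed share of $\mu$.

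\begin{lemma}\label{lem:links}
There are a list $\sE$ of at most $Cg$ pairs $e=(z_e,z_e')$ of points within distance $2$ of $Y$, and weights $\gamma_e\ge0$, with the following properties.
\begin{enumerate}
\item $|\Theta|\ge c$ at all these points, and each unit ball contains points from at most $C$ pairs.
\item $\sum_e\gamma_e\ge c$.
\item Let $N=\max_{\xi\in\Xi}|\ip{\xi}{\cdot}|$, where $\Xi$ is a finite set of unit vectors containing $\theta(z_e)$ and $\theta(z_e')$. Then for both $z=z_e$ and $z=z'_e$,
\[
\int_{Y_z}Wu\,\big(AN(\Phi)-N(\Phi)\big)\ge c\gamma_e .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a local quantity.}
Let $\nu=-L|\Phi|$, a nonnegative measure, and let $J=u-|\Phi|$. Then $0\le J\le u$ and $(L+W)J=\nu$. By the symmetry of $L+W$ and by \eqref{eq:coercive},
\[
\int W|\Phi|J=\int u\,d\nu,\qquad \int WJ^2\le2\int J\,d\nu\le2\int u\,d\nu .
\]
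Since $d\mu=WuJ\,dx$, we obtain
\begin{equation}\label{eq:local}
1=\mu(X)\le3\int u\,d\nu .
\end{equation}

For a unit vector $\xi$ put $F_\xi=|\Theta|-\ip\Theta\xi$. Then $uF_\xi\in\sS$ and $-L(uF_\xi)=\nu$. Hence for Lipschitz $\psi$,
\begin{equation}\label{eq:parts}
\int\psi u\,d\nu=-\int u^2\,\nabla F_\xi\cdot\nabla\psi+\int F_\xi\psi\,d\mu .
\end{equation}
Moreover $-\dv(u^2\nabla F_\xi)\le Wu^2F_\xi$. So Caccioppoli's inequality gives
\begin{equation}\label{eq:cacc}
\int_{B(x,1)}u^2|\nabla F_\xi|^2\le CM(x)\sup_{B(x,2)}F_\xi^2 .
\end{equation}

\emph{Step 2: the thin parts.}
Let $\Gamma$ be an end of a component $Z$, and let $D_\Gamma$ be its closed $2$-neighborhood. Define $\psi_\Gamma=(1-\dist(\cdot,\Gamma))_+$ on $Y$, and $\psi_\Gamma=0$ outside $Y\cup Z$. If $Z$ is a disc, put $\psi_\Gamma=1$ on $Z$. If $Z$ is an annulus with other end $\Gamma'$, extend $\psi_\Gamma$ to $Z$ by solving $\dv(u^2\nabla\psi_\Gamma)=0$. Thus $\psi_\Gamma+\psi_{\Gamma'}=1$ on $Z$. Let
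\[
c_Z=\int_Zu^2|\nabla\psi_\Gamma|^2 .
\]
This is the flux of $u^2\nabla\psi_\Gamma$ through either end.

Let $Z$ be an annulus, and let $z\in D_\Gamma$ and $z'\in D_{\Gamma'}$. With $\chi=\min(1,\dist(\cdot,\Gamma))$ we have $c_Z=\int_Zu^2\nabla\psi_{\Gamma'}\cdot\nabla\chi$. Since $\psi_{\Gamma'}$ vanishes on $\Gamma$, Caccioppoli's inequality up to $\Gamma$ yields
\begin{equation}\label{eq:flux}
c_Z\le CM(z)\sup_{D_\Gamma\cap Z}\psi_{\Gamma'}\le CM(z).
\end{equation}
If $s=AF/u$ with $F\in\sS$, then Lemma \ref{lem:harnack} and the maximum principle give $s\ge c\,s(z')\psi_{\Gamma'}$ on $Z$. By \eqref{eq:flux} and Harnack's inequality on $D_\Gamma$, it follows that $M(z)s(z)\ge c\,c_Zs(z')$.

Call a triple $(z,z',\kappa)$ \emph{admissible} in either of two cases:
\begin{itemize}
\item $\dist(z,z')\le C$ and $0\le\kappa\le CM(z)$;
\item $z\in D_\Gamma$ and $z'\in D_{\Gamma'}$ for the two ends of an annulus $Z$, and $\kappa=c_Z$.
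\end{itemize}
Using $AF\ge F$, we have in both cases
\begin{equation}\label{eq:admissible}
M(z)\,\frac{AF}{u}(z)\ge c\,\kappa\max\Big(\frac Fu(z),\frac Fu(z')\Big)\qquad\text{for all } F\in\sS .
\end{equation}
The same holds with $z$ and $z'$ exchanged.

\emph{Step 3: choice of the pairs.}
The function $1-\sum_\Gamma\psi_\Gamma$ is supported in $Y$. Write it as a sum of $O(g)$ nonnegative, uniformly Lipschitz functions supported in unit balls that are centered in $Y$ and have bounded overlap. Together with the $\psi_\Gamma$, these form a partition of unity.

For each member $\psi$ of the partition, \eqref{eq:parts} and \eqref{eq:cacc} give, for every unit vector $\xi$,
\begin{equation}\label{eq:twoterms}
\int\psi u\,d\nu\le CM(x)\max_DF_\xi+c_Z\max_{\Gamma'}F_\xi .
\end{equation}
If $\psi$ is supported in $B(x,1)$, then $D$ is the closure of $B(x,2)$ and the second term is absent. If $\psi=\psi_\Gamma$, then $D=D_\Gamma$ and $x\in\Gamma$, and the second term is present only when $Z$ is an annulus. It comes from Green's formula on $Z$: as $F_\xi\ge0$,
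\[
-\int_Zu^2\nabla F_\xi\cdot\nabla\psi_\Gamma\le c_Z\max_{\Gamma'}F_\xi .
\]

Fix $0<\eta<1/2$, and call a point \emph{large} if $|\Theta|\ge\eta$ there. For each $\psi$ choose a large point $z_1$ in $D$ if there is one, and otherwise in $\Gamma'$ if there is one. Put $\xi=\theta(z_1)$. If no $z_1$ exists, choose $\xi$ arbitrarily. Each term in \eqref{eq:twoterms} then has the form $\kappa F_\xi(z)$ with $\kappa\le CM(z)$.

Suppose that $z$ is not large. Then $F_\xi(z)\le2\eta$. For any unit vector $\xi'$, the function $1-\ip\Theta{\xi'}=A(uF_{\xi'})/u$ satisfies Harnack's inequality and is at least $1/2$ at $z$. Hence $1-|\Theta|\ge c$ on $Y_z$, and $M(z)\le C\mu(Y_z)$. By bounded overlap, all such terms add up to at most $C\eta$, with $C$ independent of $\eta$. Fix $\eta$ so that this total is at most $1/6$.

Suppose that $z$ is large. Then $z_1$ exists, the triple $(z_1,z,\kappa)$ is admissible, and $F_\xi(z)\le\frac12|\theta(z)-\theta(z_1)|^2$. We put $e=(z_1,z)$ in the list, with weight
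\[
\gamma_e=\kappa\,|\theta(z)-\theta(z_1)|^2 .
\]
Property (1) holds by construction, and (2) follows from \eqref{eq:local}.

\emph{Step 4: proof of (3).}
Let $x\in Y_z$. Choose $\xi\in\pm\Xi$ with $N(\Phi(x))=\ip\xi{\Phi(x)}$, and put $F=N(\Phi)-\ip\xi\Phi\in\sS$. Then
\[
AF(x)=AN(\Phi)(x)-N(\Phi(x)).
\]
At either point $y$ of the pair $e$ we have $N(\theta(y))=1$, and so
\[
\frac Fu(y)=\frac12|\Theta(y)|\,|\theta(y)-\xi|^2 .
\]
For one of the two points this is at least $\frac\eta8|\theta(z_e)-\theta(z_e')|^2$. By \eqref{eq:admissible} and Harnack's inequality, $AF(x)/u(x)\ge c\gamma_e/M(z)$. Multiply by $Wu^2$ and integrate over $Y_z$.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:4}

\subsection{A counting lemma}
The following lemma produces the third power of $R$. It will also be used for graphs.

\begin{lemma}\label{lem:count}
For every $C_1\ge1$ there are $\delta_0,C_2>0$ with the following property. Let $0<\delta<\delta_0$, $R=\log(1/\delta)$ and $m\ge\delta n>0$. Let $\tau$ be a probability measure on the unit sphere of a Euclidean space such that
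\[
\int\ip\zeta\xi^2\,d\tau(\zeta)\le C_1|\xi|^2/m\qquad\text{for all }\xi .
\]
Let $\sE$ be a set of at most $C_1n$ indices. Suppose that each $e\in\sE$ carries two unit vectors $\xi_e,\xi'_e$ and a weight $\gamma_e\ge0$, and that $\sum\gamma_e\ge1/C_1$. Put
\[
b_e(\zeta)=\max\big(|\ip{\xi_e}\zeta|,|\ip{\xi_e'}\zeta|\big),\qquad a_e=\int_{\{b_e\ge\delta\}}b_e^2\,d\tau .
\]
Assume that
\begin{equation}\label{eq:key}
\sum_{e\in S}\big(1+\sigma b_e(\zeta)\big)\gamma_e\le\frac{C_1}{R^2}\Big(\sum_{e\in S}a_e+\frac{\sigma^2}m\Big)
\end{equation}
for every unit vector $\zeta$, every nonempty $S\subset\{e:b_e(\zeta)\ge\delta\}$ and every $0\le\sigma\le\delta^{-2}$. Then $m\le C_2n/R^3$.
\end{lemma}

\begin{proof}
Discard the indices with $\gamma_e<1/(2C_1^2n)$. The remaining weights add up to at least $1/(2C_1)$, so
\begin{equation}\label{eq:squares}
\sum_e\gamma_e^2\ge\frac1{4C_1^3n}.
\end{equation}
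Taking $S=\{e\}$, $\zeta=\xi_e$ and $\sigma=0$ in \eqref{eq:key} shows that $\gamma_e\le C_1R^{-2}a_e$. Also $a_e\le2C_1/m$.

Fix $\zeta$. For each $e$ with $b_e(\zeta)\ge\delta$, define
\[
\sigma_e=\frac{C_1a_e}{R^2\,b_e(\zeta)\gamma_e}.
\]
The bounds above give $1\le\sigma_e\le4C_1^4R^{-2}\delta^{-2}$. This is at most $\delta^{-2}/4$ if $\delta_0$ is small.

For $2\le2^j\le\delta^{-2}$, apply \eqref{eq:key} with $\sigma=2^j$ and
\[
S_j=\{e:\ b_e(\zeta)\ge\delta,\ 2\sigma_e\le2^j\}.
\]
The terms containing $a_e$ are at most half of the left side, so
\[
2^{-j}\sum_{e\in S_j}b_e(\zeta)\gamma_e\le\frac{2C_1}{R^2m}.
\]
There are at most $3R$ values of $j$, and each $e$ lies in some $S_j$ with $2^j<4\sigma_e$. Summing over $j$ gives
\[
\sum_{e:\ b_e(\zeta)\ge\delta}\frac{b_e(\zeta)^2\gamma_e^2}{a_e}\le\frac{24C_1^2}{R^3m}.
\]
Now integrate over $\zeta$ with respect to $\tau$. By the definition of $a_e$, the left side becomes $\sum_e\gamma_e^2$. Comparing with \eqref{eq:squares} proves the lemma.
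\end{proof}

\subsection{The test functions}
We apply Lemma \ref{lem:count} with $n=g$ and with the pairs and weights of Lemma \ref{lem:links}. We take $\xi_e=\theta(z_e)$ and $\xi_e'=\theta(z_e')$, and let $\tau$ be the image under $\theta$ of the probability measure $\int\Pi_x\,d\mu(x)$. By Lemmas \ref{lem:position} and \ref{lem:links} and by \eqref{eq:mlarge}, only \eqref{eq:key} remains to be checked.

Fix $\zeta$, $S$ and $\sigma$ as in \eqref{eq:key}, and put
\[
N_S=\max_{e\in S}b_e,\qquad N=N_S+\sigma|\ip\zeta\cdot|,\qquad w=AN(\Phi),\qquad s=w/u .
\]

\begin{lemma}\label{lem:support}
The set $\{s>4\delta\}$ is stable.
\end{lemma}

\begin{proof}
Let $s_\zeta=A|\ip\zeta\Phi|/u$. By \eqref{eq:average}, Jensen's inequality and Lemma \ref{lem:position},
\[
\int_Ys_\zeta^2\ll g/m\le\delta^{-1}.
\]
Each $e\in S$ has a point $z$ with $s_\zeta(z)\ge|\ip\zeta{\Theta(z)}|\ge c\delta$. By Harnack's inequality, $s_\zeta\ge c\delta$ on all of $Y_z$. Bounded overlap then gives $|S|\ll\delta^{-3}$.

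Hence $N^2$ is bounded by a sum of squares of linear forms whose squared norms add up to $O(|S|+\sigma^2)=O(\delta^{-4})$. Using \eqref{eq:average} and Lemma \ref{lem:position} again, we find
\[
\int_Ys^2\ll\frac{\delta^{-4}g}{m}\le\delta^{-5},\qquad
\int_{Y_0}s^2\ll\frac{\delta^{-4}\delta^8g}{m}\le\delta^3 .
\]
By \eqref{eq:cell}, the set $\{s>4\delta\}$ meets $O(\delta^{-7})$ cells, and $s\ll\delta^{3/2}$ on $X_0$. As $\delta$ is small, \eqref{eq:small} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We estimate the integral of $w(-Lw)$ from both sides.

By Lemma \ref{lem:harnack}(1), applied to each summand of $N$,
\[
-Lw\ge W\big(AN_S(\Phi)-N_S(\Phi)\big)\ge0 .
\]
For $e\in S$, let $z$ be a point of the pair with $|\ip\zeta{\theta(z)}|=b_e(\zeta)$. Then
\[
s(z)\ge N(\Theta(z))\ge c\big(1+\sigma b_e(\zeta)\big).
\]
By Harnack's inequality, $s\ge c_0(1+\sigma b_e(\zeta))$ on $Y_z$ for a universal $c_0>0$. Lemma \ref{lem:links}(3) and bounded overlap now give
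\begin{equation}\label{eq:gain}
\int_{\{s\ge c_0\}}w\,(-Lw)\ge c\sum_{e\in S}\big(1+\sigma b_e(\zeta)\big)\gamma_e .
\end{equation}

For the upper bound, put
\[
\phi=\min\Big(1,\ \frac{(\log(s/4\delta))_+}{\log(c_0/4\delta)}\Big).
\]
By Lemma \ref{lem:support},
\[
0\le Q(w\phi)=\int w^2|\nabla\phi|^2-\int\phi^2w\,(-Lw).
\]
Since $\log(c_0/4\delta)\ge R/2$ for small $\delta$, we obtain
\begin{equation}\label{eq:cutoff}
\int_{\{s\ge c_0\}}w\,(-Lw)\le\frac4{R^2}\int_{\{s>4\delta\}}u^2|\nabla s|^2 .
\end{equation}
The inequality $Lw\le0$ says that $-\dv(u^2\nabla s)\,dx\le s\,d\mu$. Test it against $(s-4\delta)_+$, and then use \eqref{eq:average} and Jensen's inequality. This gives
\[
\int_{\{s>4\delta\}}u^2|\nabla s|^2\le\int s\,(s-4\delta)_+\,d\mu\le\int(s-2\delta)_+^2\,d\mu\le\int(N-2\delta)_+^2\,d\tau .
\]
Finally, $(N-2\delta)_+\le(N_S-\delta)_++\sigma|\ip\zeta\cdot|$, so
\begin{equation}\label{eq:mass}
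\int(N-2\delta)_+^2\,d\tau\ll\sum_{e\in S}a_e+\frac{\sigma^2}m .
\end{equation}

Together, \eqref{eq:gain}--\eqref{eq:mass} prove \eqref{eq:key} with a universal $C_1$. Lemma \ref{lem:count} yields $m\ll g/R^3$, where $R=\frac1{16}\log(g/k)$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:5}

Let $L=H-\lambda_k$, $Q(f)=\ip f{Lf}$, $m=\dim\ker L$ and $\delta=(k/n)^{1/16}$. As before, we may assume that $\delta$ is small and that $m\ge\delta n$. A set of vertices is \emph{stable} if $Q\ge0$ on the functions it supports, and \emph{small} if it has at most $\delta^{-8}$ elements.

Choose a maximal family of small unstable sets at pairwise distance at least $2$. It has at most $k$ members. So $O(\delta^8n)$ vertices lie within distance $2$ of them. Let $E\subset\ker L$ be the subspace of functions vanishing at those vertices. Then $\dim E\ge m/2$. By maximality, every small set contained in the $1$-neighborhood of the union of the supports of $E$ is stable.

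For a vector $\Phi$ of elements of $E$, put $u=|\Phi|$, and $\theta=\Phi/u$ where $u>0$. Sums involving $\theta$ run over $\{u>0\}$. For an edge $xy$ put
\[
c_{xy}=-H_{xy}u_xu_y,\qquad \gamma_{xy}=\tfrac12c_{xy}|\theta_x-\theta_y|^2 .
\]
The equation $L\Phi=0$ gives
\[
\mu(x):=-u_x(Lu)_x=\sum_y\gamma_{xy}.
\]
We write $\|\mu\|=\sum_x\mu(x)$.

Let $\Phi_0$ be a basis of $E$, and repeat the fixed point argument of Lemma \ref{lem:position} with
\[
\Sigma_\epsilon(T)=\sum_x\frac{\Phi_0(x)\Phi_0(x)^{\mathsf T}}{|\Phi_T(x)|^2+\epsilon}\Big(\frac1n+\frac{\mu_T(x)}{\|\mu_T\|+\epsilon}\Big).
\]
In the limit we drop the nonnegative terms at which $\Phi$ vanishes. We obtain a nonzero $\Phi$ such that, for all $\xi$,
\begin{equation}\label{eq:graphpos}
\sum_x\ip{\theta_x}\xi^2\le\frac{4n}m|\xi|^2,\qquad \sum_x\mu(x)\ip{\theta_x}\xi^2\le\frac{4\|\mu\|}m|\xi|^2 .
\end{equation}

We claim that $\mu\neq0$. Otherwise $\theta$ is constant on a component $U$ of $\{u>0\}$, and $|U|\le4/\delta$ by \eqref{eq:graphpos}. The function $u\mathbf 1_U$ has $Q=0$, while $L(u\mathbf 1_U)$ is nonzero at a neighbor of $U$. So $U$ together with this neighbor is small and unstable, a contradiction.

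Normalize $\|\mu\|=1$. Let $\tau$ be the image of $\mu$ under $\theta$. Let $\sE$ be the set of edges inside $\{u>0\}$, and attach to each edge the values of $\theta$ at its endpoints. Then $\sum_e\gamma_e=1/2$.

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Lemma \ref{lem:count} it suffices to check \eqref{eq:key}. Given $\zeta$, $S$ and $\sigma$, define $N_S$ and $N$ as in Section \ref{sec:4}. Put $w=N(\Phi)$ and $s=N(\theta)$, with $s=0$ where $u=0$. Then $Lw\le0$.

By \eqref{eq:graphpos} we have $|S|\ll\delta^{-3}$ and $\sum_xs_x^2\ll\delta^{-5}$. So $\{s>4\delta\}$ is small, and hence stable.

If $x$ is an endpoint of an edge of $S$, then $N_S(\theta_x)=1$ and $N_S\ge\ip{\theta_x}\cdot$. Therefore
\[
-u_x\big(LN_S(\Phi)\big)_x=\sum_yc_{xy}\big(N_S(\theta_y)-\ip{\theta_x}{\theta_y}\big)\ge\sum_{e\in S,\ e\ni x}\gamma_e .
\]
It follows that
\[
\sum_{s_x\ge1}w_x(-Lw)_x\ge\sum_{e\in S}\big(1+\sigma b_e(\zeta)\big)\gamma_e .
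\]

Define $\phi$ as in Section \ref{sec:4} with $c_0=1$, and put $t=(s-4\delta)_+$. The inequality $ab(\log a-\log b)^2\le(a-b)^2$, applied to the values of $\max(s,4\delta)$, gives
\[
s_xs_y(\phi_x-\phi_y)^2\le4R^{-2}(s_x-s_y)(t_x-t_y).
\]
We use first $Q(w\phi)\ge0$ and then $Lw\le0$ to get
\[
\sum_{s_x\ge1}w_x(-Lw)_x\le\sum_{xy\in\sE}c_{xy}s_xs_y(\phi_x-\phi_y)^2\le\frac4{R^2}\sum_x\mu(x)s_xt_x .
\]
The last sum is at most $\int(N-2\delta)_+^2\,d\tau$, which is bounded as in \eqref{eq:mass}. This proves \eqref{eq:key}.
\end{proof}

\section{Proof of Theorem \ref{thm:3}}\label{sec:6}

A transient vertex-transitive graph has at least cubic volume growth, and this implies $p_n\ll n^{-3/2}$; see \cite[Sections 5 and 14]{Woess}. This covers the case $\rho=1$, so we assume $\rho<1$.

Let $P$ be the transition operator. It is self-adjoint on $\ell^2$ with norm $\rho$, so $L=\rho-P$ is nonnegative. Let $\nu$ be the spectral measure of $L$ at a vertex $o$. It is supported in $[0,2\rho]$ and does not depend on $o$. Put $\varepsilon(t)=\nu([0,t])$.

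\begin{lemma}\label{lem:edge}
We have $\varepsilon(t)\le Ct^{3/2}$ for all $t>0$.
\end{lemma}

\begin{proof}
Given $t_0\in(0,1]$, choose $t\in[t_0,2]$ maximizing $\varepsilon(t)/t^{3/2}$. It suffices to prove the bound at this $t$. Write $\varepsilon=\varepsilon(t)>0$. Then $\varepsilon(t')\le(t'/t)^{3/2}\varepsilon$ for all $t'\ge t$.

Let $r=\lceil t^{-1/2}\rceil$, and define a polynomial $q$ of degree $2r-2$ by
\[
q(1-\cos\vartheta)=\Big(\frac{\sin(r\vartheta/2)}{r\sin(\vartheta/2)}\Big)^4 .
\]
Then $q\ge c$ on $[0,t]$, and $0\le q(x)\le\min(1,4t^2/x^2)$ on $[0,2]$. Put $f=|q(L)\mathbf 1_o|$. Taking the modulus does not increase the quadratic form of $L$. Summing over dyadic intervals gives
\[
\|f\|^2\ge c\varepsilon,\qquad \ip f{Lf}\le\int xq(x)^2\,d\nu(x)\ll t\varepsilon\ll t\|f\|^2 .
\]
The support of $f$ lies in a ball of radius $2r$, so it has at most $e^{Cr}$ vertices.

Let $\Pi$ be the spectral projection of $L$ onto $[0,t]$, and put $K_x=\Pi\mathbf 1_x/\varepsilon$. By transitivity and the Cauchy--Schwarz inequality,
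\[
K_x(x)=1,\qquad |K_x|\le1,\qquad \|K_x\|^2=1/\varepsilon,\qquad \|LK_x\|^2\le t^2/\varepsilon .
\]
For a finite set $S$ of vertices with $1$-neighborhood $S^+$, define
\[
w=\max_{x\in S^+}|K_x|,\qquad v=\max_{x\in S^+}|LK_x| .
\]
At each vertex, $w$ agrees with one of the functions $\pm K_x$, which it dominates everywhere. Hence $Lw\le v$. On $S^+$ we have $w=1$, so $Lw=\rho-1$ on $S$. Also $\|w\|^2\ll|S|/\varepsilon$ and $\|v\|^2\ll t^2|S|/\varepsilon$, which gives $\ip w{Lw}\le\ip wv\ll t|S|/\varepsilon$. Since $L\ge0$,
\begin{align*}
(1-\rho)\sum_{x\in S}f(x)&\le\ip{v-Lw}f\\
&\le\|v\|\,\|f\|+\ip w{Lw}^{1/2}\ip f{Lf}^{1/2}\ll t\sqrt{|S|/\varepsilon}\;\|f\| .
\end{align*}
Take for $S$ the $j$ vertices at which $f$ is largest. We find that the $j$-th largest value of $f$ is at most $Ct\|f\|/\sqrt{j\varepsilon}$. Squaring and summing over $j\le e^{Cr}$ gives $1\ll t^2r/\varepsilon$. Thus $\varepsilon\ll t^{3/2}$.
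\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $n$ be odd. Since $\int(\rho-x)^n\,d\nu(x)=p_n\ge0$, the integral of $|\rho-x|^n$ over $x>\rho$ is at most its integral over $x\le\rho$. By Lemma \ref{lem:edge},
\[
\int|\rho-x|^n\,d\nu(x)\le2\rho^n\int e^{-nx/\rho}\,d\nu(x)\ll\rho^nn^{-3/2}.
\]
The left side is at least $p_n$, and also at least $p_{n+1}/\rho$. This proves the bound for both parities.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Besson} G. Besson, \emph{Sur la multiplicit\'e de la premi\`ere valeur propre des surfaces riemanniennes}, Ann. Inst. Fourier \textbf{30} (1980), 109--128.

\bibitem{Buser} P. Buser, \emph{Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, 1992.

\bibitem{Cheng} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. \textbf{51} (1976), 43--55.

\bibitem{CCdV} B. Colbois and Y. Colin de Verdi\`ere, \emph{Sur la multiplicit\'e de la premi\`ere valeur propre d'une surface de Riemann \`a courbure constante}, Comment. Math. Helv. \textbf{63} (1988), 194--208.

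\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Sur la multiplicit\'e de la premi\`ere valeur propre non nulle du laplacien}, Comment. Math. Helv. \textbf{61} (1986), 254--270.

\bibitem{FKS} E. Fabes, C. Kenig and R. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations \textbf{7} (1982), 77--116.

\bibitem{FCS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem{Forster} J. Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. \textbf{65} (2002), 612--625.

\bibitem{FGPP} M. Fortier Bourque, \'E. Gruda-Mediavilla, B. Petri and M. Pineault, \emph{Three counterexamples to a conjecture of Colin de Verdi\`ere on multiplicity}, arXiv:2312.03504.

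\bibitem{FP} M. Fortier Bourque and B. Petri, \emph{Linear programming bounds for hyperbolic surfaces}, arXiv:2302.02540.

\bibitem{FHSZ} M. Fraczyk, B. Hayes, M. Sudan and Y. Zhao, \emph{Spectral non-concentration near the top for unimodular random graphs}, arXiv:2401.07165.

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Gou} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. \textbf{27} (2014), 893--928.

\bibitem{Gut} C. Guti\'errez, \emph{Harnack's inequality for degenerate Schr\"odinger operators}, Trans. Amer. Math. Soc. \textbf{312} (1989), 403--419.

\bibitem{HSZZ} M. Haiman, C. Schildkraut, S. Zhang and Y. Zhao, \emph{Graphs with high second eigenvalue multiplicity}, arXiv:2109.13131.

\bibitem{HWZ} X. He, Y. Wu and H. Zhang, \emph{Short geodesics and multiplicities of eigenvalues of hyperbolic surfaces}, arXiv:2507.10988.

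\bibitem{JTYZZ} Z. Jiang, J. Tidor, Y. Yao, S. Zhang and Y. Zhao, \emph{Equiangular lines with a fixed angle}, Ann. of Math. \textbf{194} (2021), 729--743.

\bibitem{LOT} J. R. Lee, S. Oveis Gharan and L. Trevisan, \emph{Multiway spectral partitioning and higher-order Cheeger inequalities}, J. ACM \textbf{61} (2014).

\bibitem{LM} C. Letrouit and S. Machado, \emph{Maximal multiplicity of Laplacian eigenvalues in negatively curved surfaces}, Geom. Funct. Anal. \textbf{34} (2024), 1609--1645.

\bibitem{Lewis} D. R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. \textbf{63} (1978), 207--212.

\bibitem{MRS} T. McKenzie, P. M. R. Rasmussen and N. Srivastava, \emph{Support of closed walks and second eigenvalue multiplicity of the normalized adjacency matrix}, arXiv:2007.12819.

\bibitem{Nad} N. S. Nadirashvili, \emph{Multiple eigenvalues of the Laplace operator}, Math. USSR-Sb. \textbf{61} (1988), 225--238.

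\bibitem{Sev} B. S\'evennec, \emph{Multiplicity of the second Schr\"odinger eigenvalue on closed surfaces}, Math. Ann. \textbf{324} (2002), 195--211.

\bibitem{Tang} P. Tang, \emph{Return probabilities on nonunimodular transitive graphs}, Electron. J. Probab. \textbf{27} (2022).

\bibitem{Woess} W. Woess, \emph{Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
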